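\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{\it Remark}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\HHH{\mathcal{H}}
\def\CCC{\mathcal{C}}
\def\gg{\mathfrak{g}}
\def\kk{\mathfrak{k}}
\def\lll{\mathfrak{l}}
\def\nn{\mathfrak{n}}
\def\ct{\mathfrak{t}}
\def\U{\mathrm{U}}
\def\SU{\mathrm{SU}}
\def\Id{\mathrm{Id}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Mod{\mathrm{Mod}}
\def\Ad{\mathrm{Ad}}
\newenvironment{proof}[1][Proof]{\par\noindent\textit{#1.} }{\hfill$\square$\par\medskip}

\begin{document}

\title{Simplicity of the Lyapunov spectrum of the twisted Kontsevich--Zorich cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
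\maketitle

\begin{abstract}
We prove the analogue of the Kontsevich--Zorich conjecture for cohomology with coefficients in a
generic flat unitary line bundle. Over every connected component of every stratum of Abelian
differentials of genus $g\geq2$, the twisted cocycle has $g-1$ positive Lyapunov exponents, and they
are distinct. We also prove that the lift of the Teichm\"uller flow to the bundle of
$K$-character varieties has simple fibre spectrum, without zero exponents. Here $K$ is any compact
simply connected simple Lie group and $g\geq3$, or $K=\SU(2)$ and $g\geq2$. The same holds for
random walks on the mapping class group. Cylinders define no twisted cycles for a generic line
bundle, so Forni's geometric criterion has no direct counterpart. We use instead an algebraic
criterion, which we verify on explicit products of Dehn twists.
\end{abstract}

\section{Introduction}

Each connected component $\HHH$ of a stratum of unit area translation surfaces of genus $g$ carries
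the Teichm\"uller flow and an invariant probability, the Masur--Veech measure. Parallel transport of
$H^1(X,\RR)$ along the flow is the \emph{Kontsevich--Zorich cocycle}. Its Lyapunov exponents govern
the deviations of ergodic averages of translation flows. Kontsevich and Zorich conjectured that they
are non-zero and distinct. The first assertion was proved by Forni \cite{F1}, and the whole conjecture
by Avila and Viana \cite{AV1}.

The spectral measures of translation flows are governed by another cocycle, in which $\RR$ is
replaced by a flat unitary line bundle. This \emph{twisted cocycle} was introduced by Forni \cite{F3},
and in symbolic form by Bufetov and Solomyak \cite{BS}. Forni proved a spectral gap for it.
Rajabzadeh and Safaee \cite{RS1,RS2} proved that its top exponent is positive and that its spectrum is
symmetric. To our knowledge, it was not known for $g\geq3$ whether the other exponents are non-zero
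or distinct. A non-abelian version appears in the work of Forni and Goldman \cite{FG}, who lift the
Teichm\"uller flow to bundles of character varieties and study its mixing. Related random dynamics of
Veech groups are considered in \cite{FGLM}.

The purpose of this note is to prove positivity and simplicity in both settings. Our guide is the
note of Delecroix and Matheus \cite{DM}. Forni's criterion \cite{F2} gives as many positive exponents as
the dimension spanned in homology by the core curves of parallel cylinders. Delecroix and Matheus
exhibit square-tiled surfaces where this dimension is too small. They still obtain a simple spectrum, by
checking the algebraic criterion of \cite{MMY} on explicit products of multitwists. The twisted
cocycle is an extreme case of their situation: a generic line bundle has non-trivial holonomy around
every cylinder, so that no core curve defines a twisted cycle. We follow the same plan, with a
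criterion adapted to the fact that the coefficients move under the dynamics.

Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\pi=\pi_1(S)$. We consider two kinds of
probability spaces $(Z,\zeta)$, each with a vector bundle $V$.
\begin{itemize}
\item $Z_{\U(1)}$ is the set of non-trivial characters $\chi:\pi\to\U(1)$, with Haar measure, and
$V_\chi=H^1(S,\CC_\chi)$. This space has complex dimension $2g-2$. Its intersection form is
skew-Hermitian of signature $(g-1,g-1)$.
\item Let $K$ be a compact simply connected Lie group with simple Lie algebra $\kk$. Then $Z_K$ is the
set of conjugacy classes of representations $\rho:\pi\to K$ whose centralizer is the centre of $K$,
with normalized symplectic volume. Here $V_\rho=H^1(S,\kk_\rho)=T_\rho Z_K$, a real symplectic space of
dimension $(2g-2)\dim K$.
\end{itemize}
The mapping class group $\Mod(S)$ preserves $\zeta$, so there is a flat bundle over $\HHH$ with fibre
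$Z$. The Teichm\"uller flow lifts to it by keeping the local system constant, and the lift preserves the
product of the Masur--Veech measure and $\zeta$. The twisted cocycle is parallel transport on $V$, which
we equip with the Hodge norm. For $Z_{\U(1)}$ it is defined up to scalars of modulus one, which do not
affect exponents. For $Z_K$ it is the derivative of the lifted flow along the fibres.

Our first result is the twisted Kontsevich--Zorich conjecture.

\begin{theorem}\label{t.A}
Let $\HHH$ be any connected component of a stratum of Abelian differentials of genus $g\geq2$. The
exponents of the twisted cocycle with fibre $Z_{\U(1)}$, listed with complex multiplicity, are almost
everywhere constant and satisfy
$$
\lambda_1>\lambda_2>\dots>\lambda_{g-1}>0>-\lambda_{g-1}>\dots>-\lambda_1 .
$$
\end{theorem}

The second result is its non-abelian counterpart.

\begin{theorem}\label{t.B}
Suppose that $g\geq3$, or that $g=2$ and $K=\SU(2)$. Each of the following cocycles has, at almost every
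point, $(g-1)\dim K$ distinct positive exponents, the other exponents being their opposites:
\begin{enumerate}
\item the twisted cocycle with fibre $Z_K$ over any component $\HHH$ of genus $g$;
\item the derivative cocycle on $(Z_K,\zeta)$ of any finitely supported random walk whose steps
generate the group $\Mod(S)$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Both theorems include the hyperelliptic components. We do not treat genus two for $K\neq\SU(2)$, nor
invariant measures on $\HHH$ other than the Masur--Veech measure.
\end{remark}

Our criterion (Theorem \ref{t.crit}) belongs to the line of Guivarc'h--Raugi \cite{GR},
Goldsheid--Margulis \cite{GM} and Avila--Viana \cite{AV1}. Bader and Furman \cite{BF} obtain results of
the same kind by boundary theory. We prove the form that we need in Appendix \ref{a.crit}, starting
from Ledrappier's invariance principle \cite{Le}. The Dehn twists in Rauzy--Veech groups come from
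\cite{AMY,Gu}. The action of separating twists on twisted homology is familiar from the Magnus and
Prym representations \cite{Su,Lo}. The idea of replacing a Dehn twist by a twist flow is Goldman's
\cite{G3}.

\section{Proof of the result for $Z_{\U(1)}$}\label{s.abelian}

We first state the criterion. Let $\FF$ be $\RR$ or $\CC$, and let $V$ be an $\FF$-vector space of
dimension $2n$ with a non-degenerate form $\langle\cdot,\cdot\rangle$. The form is symplectic if $\FF=\RR$,
and skew-Hermitian of signature $(n,n)$ if $\FF=\CC$. A real Lie algebra $\gg$ of infinitesimal isometries
of $V$ is called \emph{full} in the following cases:
\begin{itemize}
\item $\FF=\RR$ and $\gg=\mathfrak{sp}(V)$;
\item $\FF=\CC$, and $\gg$ is either $\mathfrak{su}(V)$ or the symplectic Lie algebra of a real form of $V$.
\end{itemize}
A full Lie algebra is simple and acts absolutely irreducibly.

Let $A$ be a countable alphabet, and let $\mu$ be a probability on $A^{\ZZ}$ that is invariant under the
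shift $\sigma$. Write $\mu^-$ and $\mu^+$ for the laws of the past $(\ell_j)_{j<0}$ and of the future
$(\ell_j)_{j\geq0}$. We say that $\mu$ has \emph{product structure} if it is equivalent to
$\mu^-\otimes\mu^+$ and every letter has positive measure.

Let $\Gamma$ be a group generated by elements $\gamma_\ell$, $\ell\in A$. Suppose that $\Gamma$ acts on a
standard probability space $(Z,\zeta)$ preserving $\zeta$. Suppose also that the action lifts linearly to a
measurable bundle $V\to Z$ of spaces as above, preserving the forms. We obtain a linear cocycle over
$$
\hat\sigma(\underline\ell,z)=(\sigma\underline\ell,\gamma_{\ell_0}z).
$$
We assume that this cocycle and its inverse are log-integrable for some measurable field of inner
products on $V$. A \emph{tensor bundle} is a real bundle built from $V$, regarded as a real bundle, by
duals and by tensor, symmetric and exterior products.

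\begin{theorem}\label{t.crit}
Suppose that $\mu$ has product structure. Suppose that there is a $\Gamma$-equivariant measurable field of
full Lie algebras $\gg_z\subset\End(V_z)$ with the following property.
\begin{itemize}
\item[$(*)$] Let $W$ be a tensor bundle, and let $m_z$ be a $\Gamma$-equivariant measurable field of
probability measures on $\PP(W_z)$, defined on a $\Gamma$-invariant subset of $Z$. Then, for almost every
$z$ in that subset, $m_z$ is carried by the lines annihilated by $\gg_z$.
\end{itemize}
Then the Lyapunov exponents are $\Gamma$-invariant functions of $z$ alone. Almost everywhere they are
symmetric about $0$, non-zero, and of multiplicity one over $\FF$.
\end{theorem}

To verify $(*)$ we use the following fact. A probability on a projective space that is invariant under a
unipotent map $\exp N$ is carried by the lines annihilated by $N$. Indeed, every orbit converges to such a
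line, and almost every point is recurrent.

For an isotropic vector $v$, put $N_v(x)=\langle x,v\rangle v$. A set of non-zero vectors is
\emph{connected} if the graph joining its non-orthogonal pairs is connected.

\begin{lemma}\label{l.lin}
\begin{enumerate}
\item Let $\gg$ be a Lie algebra generated by nilpotent infinitesimal isometries of $V$. If $\gg$ is
irreducible over $\FF$ and contains some $N_v\neq0$, then it is full.
\item Let $\mathcal V$ be a connected spanning set of isotropic vectors. Then the $N_v$, $v\in\mathcal V$,
generate a full Lie algebra, and $\mathcal V$ contains a connected basis.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The commutant of $\gg$ is a division algebra preserving the line $\FF v$. So $\gg$ is absolutely
irreducible. Being traceless, it is semisimple. A connected irreducible algebraic subgroup of
$\mathrm{SL}(2n,\CC)$ that contains a transvection is the special linear group or a symplectic group
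\cite[Proposition 6.4]{BH}. This settles the case $\FF=\RR$.

If $\FF=\CC$, then $\gg\cap i\gg=0$, so $\gg$ is a real form of $\mathfrak{sl}(V)$ or of
$\mathfrak{sp}(V,B)$ for a bilinear symplectic form $B$. In the first case $\gg=\mathfrak{su}(V)$. In the
second, the antilinear map $J$ defined by $\langle x,y\rangle=B(x,Jy)$ commutes with $\gg$, so $J^2$ is a
scalar. This scalar is positive, because $J$ preserves the line $\CC v$. After rescaling, $J$ is a real
structure, and $\gg$ is the symplectic Lie algebra of its fixed space.

(2) A non-zero invariant subspace is not orthogonal to all of $\mathcal V$, so it contains an element of
$\mathcal V$. By connectedness it contains all of them, and (1) applies. Next, take a maximal connected
independent subset of $\mathcal V$, with span $V'$. By maximality, the elements of $\mathcal V$ outside $V'$
are orthogonal to $V'$. By connectedness there are none.
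\end{proof}

We now recall the coding of the Teichm\"uller flow; see \cite{V} and \cite[\S\S3--4]{AGY}. Fix a labelled
Rauzy diagram associated with $\HHH$ and a base vertex. The vertex describes a polygon with a top row and a
bottom row of sides, glued in pairs labelled by letters $\alpha$. We identify the glued surface with $S$ and
mark the leftmost vertex $o$. Each arrow of the diagram cuts off a triangle and glues it back elsewhere.
Hence each loop at the base vertex defines a mapping class of $(S,o)$. Let $\Gamma$ be the group generated
by these classes. It acts on $Z$ and, since it fixes $o$, linearly on $V$.

On a finite cover of $\HHH$ the flow has a cross-section, defined by a suitable loop $\delta_*$, with the
following properties.
\begin{enumerate}
\item[(i)] The first return map, with the induced measure, is isomorphic to a shift $(A^\ZZ,\mu)$ with product
structure. The letters $\ell\in A$ are loops of the diagram. Parallel transport up to the first return is
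the mapping class $\gamma_{\ell_0}$ of the loop $\ell_0$.
\item[(ii)] The loop $\delta_*$ and all loops $\delta_*\delta\delta_*$ are concatenations of letters. In
particular the $\gamma_\ell$ generate $\Gamma$.
\item[(iii)] The marked surfaces in the section lie in a compact subset of Teichm\"uller space.
\end{enumerate}
The Hodge norm of a class is the least $L^2$ norm of a closed form representing it. A quasiconformal map of
dilatation $e^{2t}$ therefore changes it by a factor of at most $e^t$, for every unitary local system. Equip
$V$ with the Hodge norm of one fixed complex structure on $S$. By (iii) and the integrability of the return
time, the return cocycle and its inverse are log-integrable. Their exponents are those of the flow multiplied
by the mean return time. Thus it suffices to apply Theorem \ref{t.crit} to $\Gamma$.

Let $\theta_\alpha$ be the simple closed curve that joins the midpoints of the two sides labelled $\alpha$.
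Two curves $\theta_\alpha,\theta_\beta$ cross once if $\alpha,\beta$ occur in different orders in the two
rows. Otherwise they are disjoint. The classes of the $\the\theta_\alpha$ span $H_1(S,\RR)$, and they form a
connected set because the permutation is irreducible. We write $T_c$ for the Dehn twist about $c$.

\begin{lemma}[cf.\ \cite{AMY,Gu}]\label{l.twists}
Every $T_{\theta_\alpha}$ belongs to $\Gamma$.
\end{lemma}

\begin{proof}
First consider a vertex at which $\alpha$ is last in one row, say the top row. Let $\beta_1,\dots,\beta_k$
follow $\alpha$ in the bottom row. Draw the diagonal joining the left ends of the two sides $\alpha$. After
these two sides are glued, the part of the polygon to the right of the diagonal is an annulus with core
$\theta_\alpha$. One of its boundary components is $\beta_1\cdots\beta_k$, and the side $\alpha$ is a
cross-cut. An arrow with winner $\alpha$ moves the end of this cross-cut past one of the $\beta_j$. After $k$
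such arrows we return to the same vertex, and the cross-cut has made a full turn. This cycle therefore
defines $T_{\theta_\alpha}^{\pm1}$.

In general, take a shortest path from the base vertex to a vertex at which $\alpha$ is last in a row. Such a
path exists, because every letter wins somewhere in the diagram. Along it $\alpha$ neither wins nor loses, so
the triangles that are moved avoid $\theta_\alpha$, and this curve is unchanged. Close the path up to a loop,
once with the above cycle inserted and once without. The quotient of the two mapping classes is
$T_{\theta_\alpha}^{\pm1}$.
\end{proof}

From now on in this section $Z=Z_{\U(1)}$, and we identify $V_\chi$ with $H_1(S,\CC_\chi)$ by Poincar\'e
duality. If $\theta_\alpha$ and $\theta_\beta$ cross, let $c_{\alpha\beta}$ be the boundary of a regular
neighbourhood of their union. This curve is separating, and the chain relation gives
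$$
T_{c_{\alpha\beta}}=(T_{\theta_\alpha}T_{\theta_\beta})^6\in\Gamma .
$$
Every character is trivial on a separating curve $c$. So $c$, with a flat section of unit length, defines an
isotropic vector $v_c\in V_\chi$, unique up to a scalar of modulus one. The twist $T_c$ fixes $\chi$ and acts
on $V_\chi$ by $\Id\pm N_{v_c}$.

\begin{lemma}\label{l.gram}
For almost every $\chi$, some of the vectors $v_{c_{\alpha\beta}}$ form a connected spanning set of $V_\chi$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.lin}, we can choose $2g$ of the $\theta_\alpha$ that form a connected basis of $H_1(S,\RR)$.
We use only these. Call $\{\alpha,\beta\}$ an edge if $\theta_\alpha$ crosses $\theta_\beta$.

The curve $c_{\alpha\beta}$ is freely homotopic to the commutator of $\theta_\alpha$ and $\theta_\beta$, based
at their crossing. Up to a scalar of modulus one, $v_{c_{\alpha\beta}}$ is therefore the twisted cycle
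$$
v_{\alpha\beta}=(1-\chi(\theta_\beta))\,\tilde\theta_\alpha-(1-\chi(\theta_\alpha))\,\tilde\theta_\beta ,
$$
where the tildes denote the twisted chains carried by the based loops. To compute the pairing of two such
cycles, move the second into general position. Each crossing of two of the loops contributes its sign,
times the value of $\chi$ on some homology class, times the two coefficients. Hence the pairing is a Laurent
polynomial in $\chi$.

Put $\chi=e^{i\varepsilon t}$ with $t\in H^1(S,\RR)$, and write $t_\alpha=t(\theta_\alpha)$. The preceding
description gives
\begin{equation}\label{e.limit}
\langle v_{\alpha\beta},v_{\alpha'\beta'}\rangle
=\varepsilon^2\,(u_{\alpha\beta}\cdot u_{\alpha'\beta'})+O(\varepsilon^3),
\qquad u_{\alpha\beta}=t_\beta\theta_\alpha-t_\alpha\theta_\beta ,
\end{equation}
where the dot is the usual intersection number.

Suppose that no $t_\alpha$ vanishes. As the graph of edges is connected, the $u_{\alpha\beta}$ span $\ker t$.
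The intersection form has rank $2g-2$ on this hyperplane. By \eqref{e.limit}, some minor of size $2g-2$ of the
Gram matrix of the $v_{\alpha\beta}$ is a non-zero Laurent polynomial. Thus the $v_{\alpha\beta}$ span
$V_\chi$ for almost every $\chi$.

For two distinct edges $\{\alpha,\beta\}$ and $\{\beta,\kappa\}$ we have
$$
u_{\alpha\beta}\cdot u_{\beta\kappa}
=t_\beta t_\kappa(\theta_\alpha\cdot\theta_\beta)-t_\beta^2(\theta_\alpha\cdot\theta_\kappa)
+t_\alpha t_\beta(\theta_\beta\cdot\theta_\kappa).
$$
This is a non-zero polynomial in the independent variables $t_\alpha,t_\beta,t_\kappa$. So, for almost every
$\chi$, adjacent edges give non-orthogonal vectors, and the set is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Let $c$ run through the $\Gamma$-orbits of the curves $c_{\alpha\beta}$, and let $\gg_\chi$ be generated by the
$N_{v_c}$. This is an equivariant measurable field. By Lemma \ref{l.gram}, for almost every $\chi$ the non-zero
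$v_c$ form a connected spanning set, because a non-zero vector pairs non-trivially with some element of any
spanning set. By Lemma \ref{l.lin}, $\gg_\chi$ is full.

Each $T_c$ lies in $\Gamma$ and fixes $\chi$. An equivariant measure $m_\chi$ is therefore invariant under
$\Id\pm N_{v_c}$, and so is carried by the lines annihilated by $N_{v_c}$. There are countably many $c$, so
$(*)$ holds and Theorem \ref{t.crit} applies.

Finally, each non-zero class of $H_1(S,\ZZ)$ has an infinite orbit under some $T_{\theta_\alpha}$. By Fourier
series, $\Gamma$ is ergodic on $Z_{\U(1)}$. The exponents are thus constant.
\end{proof}

\section{Proof of the results for $Z_K$}

In this section $g$ and $K$ are as in Theorem \ref{t.B}, and $r$ is the rank of $K$. We write $(\cdot|\cdot)$
for the invariant inner product on $\kk$ that defines the symplectic form. The space $Z_K$ is a connected real
analytic manifold, and it is dense in $\Hom(\pi,K)/K$, since it is a non-empty Zariski open subset of the
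irreducible moduli space of semistable bundles (see \cite{Ra,G1}). We use this in two ways. An analytic
function on $Z_K$ that is not identically zero is non-zero almost everywhere. For a polynomial function of
$\rho$, non-vanishing may be tested at any point of $\Hom(\pi,K)$.

We recall Goldman's twist flows \cite{G2,G3,PX}. Let $c$ be a non-separating simple closed curve. On an open set
of full measure $\rho(c)$ is regular. Its centralizer has a Cartan subalgebra $\ct_c$ as Lie algebra, and
$\rho(c)$ is conjugate to $\exp h_c(\rho)$ for a unique point $h_c(\rho)$ of a fixed Weyl alcove. Regluing
along $c$ by elements of the centralizer defines a Hamiltonian action $\Phi$ of the maximal torus $\TT$, with
moment map $h_c$. Up to the choice of the direction of twisting,
\begin{equation}\label{e.twist}
T_c(\rho)=\Phi_{\exp h_c(\rho)}(\rho).
\end{equation}
Let $\xi_c:\ct_c\to V_\rho$ be the infinitesimal action, and let $U_c$ be its image. The space $U_c$ is
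isotropic. It contains the Hamiltonian vector of $\rho\mapsto f(\rho(c))$ for each smooth class function $f$.
If $c$ and $c'$ cross once, and both are based at the crossing, then
\begin{equation}\label{e.goldman}
\langle\xi_c(x),\xi_{c'}(x')\rangle=\pm(x|x').
\end{equation}
Put $N_c=\sum_iN_{\xi_c(x_i)}$, where $(x_i)$ is an orthonormal basis of $\ct_c$.

\begin{lemma}\label{l.avg}
Let $W$ be a tensor bundle, and let $m_\rho$ be a $T_c$-equivariant measurable field of probability measures
on $\PP(W_\rho)$, defined on a $T_c$-invariant set. Then $m_\rho$ is carried by the lines annihilated by $N_c$
for almost every $\rho$ in this set.
\end{lemma}

\begin{proof}
Extend $m$ by zero. Differentiating \eqref{e.twist} gives
$DT_c=D\Phi_{\exp h_c(\rho)}\circ(\Id\pm N_c)$. Moreover $\Phi$ preserves $\zeta$, $h_c$ and the field $N_c$.
It follows that, for almost every $\rho$, the finite measure
$$
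\int_{\TT}(D\Phi_u)^{-1}_*\,m_{\Phi_u\rho}\,du
$$
on $\PP(W_\rho)$ is invariant under $\Id\pm N_c$. It is therefore carried by the lines annihilated by $N_c$.
The same is then true of the integrand for almost every $u$, and we conclude by Fubini's theorem.
\end{proof}

Let $\Gamma_0$ be the group generated by the $T_{\theta_\alpha}$, and let $\CCC$ be the union of the
$\Gamma_0$-orbits of the $\theta_\alpha$. Then $T_c\in\Gamma_0$ for all $c\in\CCC$. We need two further
properties of $\CCC$.

First, the graph on $\CCC$ that joins curves crossing once is connected. Indeed, the family $(\theta_\beta)$ is
connected, and it shares the curve $\theta_\alpha$ with its image under $T_{\theta_\alpha}^{\pm1}$; now induct
on word length. Second, the homology classes of the curves of $\CCC$ are Zariski dense in $H_1(S,\RR)$. Indeed,
by Lemma \ref{l.lin} the image of $\Gamma_0$ is Zariski dense in the symplectic group.

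\begin{lemma}\label{l.span}
For almost every $\rho$, the spaces $U_c$, $c\in\CCC$, span $V_\rho$.
\end{lemma}

\begin{proof}
Let $p$ be a homogeneous invariant polynomial on $\kk$ of degree $d>0$. Choose an analytic class function
$f_p$ on $K$ with $f_p(\exp x)=p(x)+O(|x|^{d+1})$. To obtain one, match this jet by a polynomial in matrix
coefficients and average over conjugation. It suffices to find one point of $Z_K$ at which the differentials
of the functions $f_p(\rho(c))$ span the cotangent space.

Fix standard generators $a_i,b_i$ of $\pi$, and write each $c\in\CCC$ as a word in them. For
$\eta\in\Hom(H_1(S,\RR),\kk)$, let $\rho_{\varepsilon,\eta}\in K^{2g}$ send each generator $s$ to
$\exp(\varepsilon\eta(s))$. The function $\varepsilon^{-d}f_p(\rho_{\varepsilon,\eta}(c))$ is analytic in
$(\varepsilon,\eta)$, and its value at $\varepsilon=0$ is $p(\eta(c))$.

\smallskip
\emph{Suppose that $g\geq3$.} Let $\mathfrak s\subset\kk$ be a principal $\mathfrak{su}(2)$, with basis
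$e_1,e_2,e_3$. Define $\eta_0(a_i)=e_i$ for $i\leq3$, and $\eta_0=0$ on the other generators. We claim that the
common kernel of the differentials at $\eta_0$ of the functions $p(\eta(c))$ has dimension at most $\dim K$.

Let $w$ lie in this kernel. By Zariski density, $dp_{\eta_0(c)}(w(c))=0$ for all $c\in H_1(S,\RR)$. Non-zero
elements of $\mathfrak s$ are regular in $\kk$, and at a regular element the gradients of the invariant
polynomials span the centralizer. Hence $w(c)$ is orthogonal to the centralizer of $\eta_0(c)$ whenever
$\eta_0(c)\neq0$.

By \cite{Ko}, the $\mathfrak s$-module $\kk$ is an orthogonal sum of spaces $H_k$ of harmonic polynomials of
degree $k\geq1$ on $\mathfrak s\simeq\RR^3$. In $H_k$, the line fixed by $x\neq0$ is dual to evaluation at
$x$. So each component $w_k:H_1(S,\RR)\to H_k$ of $w$ satisfies
$$
w_k(c)\big(\eta_0(c)\big)=0\quad\mbox{for all }c .
$$
Adding to $c$ an element of $\ker\eta_0$ shows that $w_k$ vanishes on $\ker\eta_0$. Thus $w_k$ is given by a
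triple $(h_1,h_2,h_3)\in H_k^3$ with $\sum x_ih_i(x)=0$. The map $(h_i)\mapsto\sum x_ih_i$ has image
$H_{k+1}\oplus|x|^2H_{k-1}$. Its kernel therefore has dimension
$$
3(2k+1)-(2k+3)-(2k-1)=\dim H_k .
$$
Summing over the components proves the claim.

Finitely many pairs $(p,c)$ suffice to define this kernel. By semicontinuity, for small $\varepsilon\neq0$ the
same bound holds for the functions $f_p(\rho(c))$ on a neighbourhood of $\rho_{\varepsilon,\eta_0}$ in
$K^{2g}$. This point is a representation of $\pi$, since it sends every $b_i$ to $1$. So the neighbourhood
contains a representation whose class lies in $Z_K$. There the common kernel contains the tangent space of the
conjugation orbit, which has dimension $\dim K$. The two spaces are equal, as required.

\smallskip
\emph{Suppose that $g=2$ and $K=\SU(2)$.} Let $e_1,e_2,e_3$ be an orthonormal basis of $\kk$. Define
$\eta_0(a_i)=e_i$ and $\eta_0(b_i)=0$ for $i=1,2$, and take $p(x)=|x|^2$. The kernel is now defined by
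$(w(c)|\eta_0(c))=0$ for all $c$. It has dimension $5$: the $e_3$-component of $w$ is arbitrary, and the rest is
a multiple of $[e_3,\eta_0]$.

Add to our functions the three components of
$\varepsilon^{-2}\log\rho_{\varepsilon,\eta}([a_1,b_1][a_2,b_2])$, which vanish on representations of $\pi$.
At $\varepsilon=0$ this map is $\sum_i[\eta(a_i),\eta(b_i)]$. Its differential
$w\mapsto\sum_i[e_i,w(b_i)]$ has rank $2$ on the above kernel. The new common kernel has dimension $3$, and we
conclude as before.
\end{proof}

For two Cartan subalgebras $\ct,\ct'$, let $P(\ct,\ct')\in\End(\ct)$ be the orthogonal projection to $\ct'$
followed by the orthogonal projection back to $\ct$. Suppose that $c$ and $c'$ cross once. By
\eqref{e.goldman},
\begin{equation}\label{e.NN}
N_cN_{c'}\,\xi_c(x)=-\xi_c\big(P(\ct_c,\ct_{c'})x\big).
\end{equation}
From a connected basis made of curves $\theta_\alpha$, choose three curves $c_0,c_1,c_2$ such that $c_0$ crosses
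each of $c_1$ and $c_2$ once. Put $P_j=P(\ct_{c_0},\ct_{c_j})$ for $j=1,2$. We regard both operators as acting
on $\ct_{c_0}$, by parallel transport along $c_0$.

\begin{lemma}\label{l.angles}
For almost every $\rho$, the operator $P_1$ is invertible with distinct eigenvalues, and $P_1,P_2$ generate the
algebra $\End(\ct_{c_0})$.
\end{lemma}

\begin{proof}
The projection onto $\ct_c$ is a rational function of $\Ad\,\rho(c)$ on the regular set. So our conditions
amount to the non-vanishing of polynomial functions of $\rho$, and one example suffices. If $r=1$, an abelian
representation with $\rho(c_0),\rho(c_1),\rho(c_2)$ regular is an example. We may thus assume that $g\geq3$.

We first find Cartan subalgebras $\ct,\ct',\ct''$ with the required properties. Take $Y=\sum_\varphi Y_\varphi$
in $\ct^\perp$, decomposed along the real root planes. Then
$$
P\big(\ct,\Ad(e^{\varepsilon Y})\ct\big)=\Id-\varepsilon^2Q_Y+O(\varepsilon^3),
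\qquad (Q_Yx|x)=\sum_\varphi|Y_\varphi|^2\varphi(x)^2 .
$$
Give the simple roots the weights $|Y_\varphi|^2=\delta,\delta^2,\dots,\delta^r$, with $\delta$ small, and give
the other roots weight zero. Then $Q_Y$ has distinct eigenvalues, and so has finitely many invariant
subspaces. The root system is irreducible, so no proper non-zero subspace is invariant under all the
operators $\varphi\otimes\varphi$. Hence, for generic $Y'$, the operators $Q_Y$ and $Q_{Y'}$ have no common
proper non-zero invariant subspace. As they are symmetric and $Q_Y$ has distinct eigenvalues, they generate
$\End(\ct)$. These conditions are open. So $\ct'=\Ad(e^{\varepsilon Y})\ct$ and
$\ct''=\Ad(e^{\varepsilon Y'})\ct$ work for small $\varepsilon\neq0$.

Now choose standard generators of $\pi$ such that $a_1,b_1,a_2$ span the same subspace of $H_1(S,\RR)$ as
$c_0,c_1,c_2$. Prescribe $\eta$ on this subspace so that $\eta(c_0),\eta(c_1),\eta(c_2)$ are regular elements
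of $\ct,\ct',\ct''$ respectively. Put $\eta(a_3)=\eta(b_1)$ and $\eta(b_3)=\eta(a_1)$, and put $\eta=0$ on the
remaining generators. Then $\rho_{\varepsilon,\eta}$ satisfies the surface relation for every $\varepsilon$.
As $\varepsilon\to0$, its three Cartan subalgebras tend to $\ct,\ct',\ct''$. This gives the example.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
Let $\gg_\rho$ be generated by the $N_c$, $c\in\CCC$. We show that $\gg_\rho=\mathfrak{sp}(V_\rho)$ for almost
every $\rho$.

All pairs of curves crossing once are equivalent under $\Mod(S)$. By Lemma \ref{l.angles}, the pairing
\eqref{e.goldman} is therefore non-degenerate for all such pairs $c,c'$, almost everywhere. Then $\xi_c$ is
injective, and $N_{c'}$ maps $U_c$ isomorphically onto $U_{c'}$.

Let $V'\neq0$ be a $\gg_\rho$-invariant subspace. By Lemma \ref{l.span}, $N_cV'\neq0$ for some $c$, so
$V'\cap U_c\neq0$. The graph on $\CCC$ is connected, so $\dim(V'\cap U_c)$ does not depend on $c$. By
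\eqref{e.NN}, the space $V'\cap U_{c_0}$ is invariant under $P_1$ and $P_2$. By Lemma \ref{l.angles} it is all of
$U_{c_0}$. Hence $V'$ contains every $U_c$, and $V'=V_\rho$. So $\gg_\rho$ is irreducible.

Next choose orthonormal bases $(x_i)$ of $\ct_{c_0}$ and $(y_i)$ of $\ct_{c_1}$ with
$(x_i|y_j)=s_i\delta_{ij}$. The $s_i^2$ are the eigenvalues of $P_1$, so they are distinct. Put
$v_i=\xi_{c_0}(x_i)$. Then $N_{c_0}=\sum_iN_{v_i}$, and \eqref{e.goldman} gives
$$
\big[[N_{c_0},N_{c_1}],N_{v_i}\big]=-2s_i^2N_{v_i}.
$$
Hence each $N_{v_i}$ belongs to $\gg_\rho$. By Lemma \ref{l.lin}, $\gg_\rho=\mathfrak{sp}(V_\rho)$.

By Lemma \ref{l.avg}, property $(*)$ holds for the field $\mathfrak{sp}(V_\rho)$ and for every group of mapping
classes that contains $\Gamma_0$. For part (1), apply Theorem \ref{t.crit} to the coding of Section
\ref{s.abelian}, using Lemma \ref{l.twists}. For part (2), apply it to the Bernoulli shift on the steps of the
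walk. In this case the cocycle is bounded in the Hodge norm, since each step has a quasiconformal
representative.
\end{proof}

\appendix

\section{Proof of Theorem \ref{t.crit}}\label{a.crit}

Write a sequence as $(a,b)$, where $a$ is its past and $b$ its future. Let $V=E_1\oplus\dots\oplus E_k$ be the
Oseledets splitting at $(a,b,z)$, with exponents $\lambda_1>\dots>\lambda_k$. Consider the flags
$$
F^u_j=E_1\oplus\dots\oplus E_j,\qquad F^s_j=E_j\oplus\dots\oplus E_k .
$$
The flag $F^s$ is determined by forward iteration, so it is a function of $(b,z)$. Likewise $F^u$ is a function
of $(a,z)$. The exponents and their multiplicities are determined in both ways. By the product structure they
are functions of $z$ alone, and so they are invariant under each $\gamma_\ell$. Restricting to invariant subsets
of $Z$, we may assume that the multiplicities are constant.

The form is invariant, so by recurrence $E_i\perp E_j$ unless $\lambda_i+\lambda_j=0$. Hence the spectrum is
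symmetric. The space of exponent zero has even dimension, and if $\FF=\CC$ it has signature $(q,q)$ for some $q$.
It remains to exclude the possibility that some $E=E_i$ has dimension at least $2$ over $\FF$. Suppose that it
does.

\medskip\noindent
\emph{Step 1: the grading of $\gg$.} Let $\Lambda$ act on $E_j$ as the scalar $\lambda_j$. The Oseledets spaces of
$\End(V)$ are the eigenspaces of $\mathrm{ad}\,\Lambda$. The subbundle $\gg$ is invariant, so it splits along
them. Thus $\Lambda$ normalizes $\gg$. Derivations of $\gg$ are inner and $\gg$ is absolutely irreducible, so
$\Lambda$ differs from an element of $\gg$ by a scalar. Since $\Lambda$ is traceless, $\Lambda\in\gg$.

Write $\gg=\nn^u\oplus\lll\oplus\nn^s$ for the positive, zero and negative parts of $\mathrm{ad}\,\Lambda$. The
restriction $\lll|_E$ contains one of the following:
\begin{itemize}
\item $\mathfrak{sl}(E)$ or $\mathfrak{su}(q,q)$, if $\gg$ is unitary;
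\item the special linear or the symplectic Lie algebra of $E$, or of a real form of $E$, if $\gg$ is symplectic.
\end{itemize}
In all cases
\begin{equation}\label{e.levi}
\lll|_E\mbox{ is irreducible over $\FF$ and contains a non-zero nilpotent operator.}
\end{equation}
Denote the $\lll$-component of $X\in\gg$ by $X_0$. Let $\lll'$ be the span of the elements $[X,Y]_0$ with
$X\in\nn^s$ and $Y\in\nn^u$. Then $\nn^u\oplus\lll'\oplus\nn^s$ is an ideal of $\gg$. If $k\geq2$, it is non-zero,
and so $\lll'=\lll$.

\medskip\noindent
\emph{Step 2: the invariance principle.} Ledrappier's theorem (\cite[Theorem 1]{Le}; see also \cite{AV2}) states
the following. Consider an invertible probability preserving map $f$ and a real linear cocycle over it. Assume
that the cocycle and its inverse are log-integrable, and that all its exponents are equal at almost every point.
Let $\mathcal B$ be a $\sigma$-algebra such that $f^{-1}\mathcal B\subset\mathcal B$, the iterates of $\mathcal B$
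generate, and the cocycle is $\mathcal B$-measurable. Then every invariant probability on the projective bundle
that projects to the base measure has $\mathcal B$-measurable conditional measures.

Choose such an invariant probability on the real projective bundle of $E$; one exists by the usual averaging
argument. Let $m(a,b,z)$ be its conditional measures. The bundle $E$ is equivariantly isomorphic to
$F^s_i/F^s_{i+1}$. In a measurable orthonormal frame, the cocycle on this quotient depends only on $(b,z)$, and
its only exponent is $\lambda_i$. Apply the theorem to this quotient, and then to $F^u_i/F^u_{i-1}$ with time
reversed. We obtain:
\begin{equation}\label{e.inv}
\begin{array}{l}
\mbox{the image of $m$ in $\PP(F^s_i/F^s_{i+1})$ depends only on $(b,z)$;}\\[2pt]
\mbox{the image of $m$ in $\PP(F^u_i/F^u_{i-1})$ depends only on $(a,z)$.}
\end{array}
\end{equation}
If $k=1$, then $m$ depends only on $z$, and so it is $\Gamma$-equivariant. This contradicts $(*)$, because
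$\gg_z$ annihilates no non-zero vector of $V_z$. Hence $k\geq2$. From now on we replace $m$ by its image in the
projective space of $E$ over $\FF$.

\medskip\noindent
\emph{Step 3: equations satisfied by the flags.} By the Pl\"ucker and Segre embeddings, regard $F^u(a,z)$ as a
point of $\PP(W_z)$ for a tensor bundle $W$. Let $I_d(z)$ be the space of homogeneous polynomials of degree $d$ on
$W_z$ that vanish at $F^u(a,z)$ for $\mu^-$-almost every $a$. It is measurable in $z$, being the kernel of the
quadratic form $P\mapsto\int|P(F^u(a,z))|^2\,d\mu^-(a)$, evaluated on unit vectors.

We have $F^u(a\ell,\gamma_\ell z)=\gamma_\ell F^u(a,z)$. By the product structure, the image of $\mu^-$ under
$a\mapsto a\ell$ is absolutely continuous with respect to $\mu^-$. Therefore
$I_d(\gamma_\ell z)\subset\gamma_\ell I_d(z)$. Since $\gamma_\ell$ preserves $\zeta$, the two dimensions have the
same integral, and equality holds almost everywhere. Thus $I_d$ is $\Gamma$-equivariant. Apply $(*)$ to the Dirac
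mass at its top exterior power. We find that $I_d(z)$ is invariant under the connected group $G_z$ with Lie algebra
$\gg_z$.

Consequently, for almost every $(a,z)$, a homogeneous polynomial that vanishes at almost every $F^u(a',z)$ vanishes
on the whole orbit $G_zF^u(a,z)$. The same statement holds for $F^s$.

\medskip\noindent
\emph{Step 4: the contradiction.} Fix a typical $(a,b,z)$, and write $F^u,F^s,E,m,G$ for the objects at this point.
By Furstenberg's lemma \cite[\S3.2]{Zi}, the stabilizer of $m$ is either compact modulo scalars or preserves a
non-empty finite set of proper non-zero $\FF$-subspaces. So it lies in a real algebraic group $H$ whose Lie algebra
either contains no non-zero nilpotent or is reducible over $\FF$. By \eqref{e.levi},
\begin{equation}\label{e.not}
\lll|_E\not\subset\mathrm{Lie}(H).
\end{equation}

If $(F,F')$ is a pair of opposite flags of the types of $(F^u,F^s)$, then $F_i\cap F'_i$ maps isomorphically onto
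both $F_i/F_{i-1}$ and $F'_i/F'_{i+1}$. When two such pairs share a flag, the corresponding spaces are therefore
identified. Going around the cycle
$$
(F^u,F^s)\to(F,F^s)\to(F,F')\to(F^u,F')\to(F^u,F^s)
$$
defines $h(F,F')\in\mathrm{GL}(E)$. This is a regular map on the Zariski open set of real flags for which all four
pairs are opposite.

By \eqref{e.inv} and the product structure, $h(F^u(a',z),F^s(b',z))$ preserves $m$ for
$\mu^-\otimes\mu^+$-almost every $(a',b')$. In particular it lies in $H$. Compose an equation of $H$ with $h$, and
clear denominators by a polynomial that is non-zero at $(F^u,F^s)$. We obtain a bihomogeneous polynomial that
vanishes at $(F^u(a',z),F^s(b',z))$ for almost every $(a',b')$. Applying Step 3 in each variable in turn gives
$$
h(xF^u,yF^s)\in H\qquad\mbox{for all $x,y\in G$ near the identity.}
$$

Take $x=\exp(sX)$ and $y=\exp(tY)$, with $X\in\nn^s$ and $Y\in\nn^u$. Write $x^{-1}y=nDn'$. Here $D$ preserves each
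$E_j$, while $n$ and $n'$ preserve $F^u$ and $F^s$ respectively and act trivially on their graded pieces. The four
identifications in the cycle are
$$
v\ \longmapsto\ xv\ \longmapsto\ xnv=y\,n'^{-1}D^{-1}v\ \longmapsto\ yD^{-1}v\ \longmapsto\ D^{-1}v .
$$
Thus $h(xF^u,yF^s)=D^{-1}|_E$, which is the identity if $s=0$ or $t=0$. Comparing the coefficients of $st$ in
$x^{-1}y=nDn'$ gives
$$
\frac{\partial^2}{\partial s\,\partial t}\Big|_{s=t=0}h(xF^u,yF^s)=[X,Y]_0|_E .
$$
This mixed derivative belongs to $\mathrm{Lie}(H)$. By Step 1 the elements $[X,Y]_0$ span $\lll$, which contradicts
\eqref{e.not}. Hence every Oseledets space is a line, and the theorem follows. \hfill$\square$

\end{document}
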